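\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\advance\hoffset-20mm \advance\textwidth40mm

\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\srk}{srk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Tori acting on simple groups and their homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The largest torus acting effectively on the underlying variety of a simple algebraic group $G$ has dimension $2\rk G$, unless $G$ is of type $D_4$. For $\SO(8)$ the answer is ten. A similar bound holds for every homogeneous space of $G$ with solvable stabilizer. For smooth actions we prove Hsiang's conjecture on the torus degree of symmetry for all compact simple groups outside the series $D_n$. The proofs use the Frobenius map on the loop space cohomology of fixed point sets.
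\end{abstract}

\maketitle

\section{Introduction}

We consider torus actions on homogeneous spaces over an algebraically closed field $\kk$ of characteristic zero. The {\it symmetry rank} $\srk X$ of a variety $X$ is the largest dimension of an algebraic torus acting on $X$ effectively. A normal variety is toric exactly when $\srk X=\dim X$. Arzhantsev and Gaifullin~\cite{AG} found all homogeneous spaces of semisimple groups with this property. Their list is short, and it leads to the problem of computing the symmetry rank of other homogeneous spaces, beginning with the group itself.

Let $G$ be a connected semisimple group with a maximal torus $T_G$, and let $H\subseteq T_G$ be a closed subgroup. The torus $T_G\times T_G/H$ acts on $G/H$ by left and right translations with finite kernel, so $\srk G/H\ge 2\rk G-\rk H$. The automorphism group of such a variety is usually infinite-dimensional, and a larger torus may exist.

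\begin{example}\label{oct}
Let $N$ be the quadric of octonions of norm one, and let $l_x$ be left multiplication by $x$. The map $(x,g)\mapsto l_xg$ is an isomorphism of varieties $N\times\SO(7)\to\SO(8)$. Hence a torus of dimension $4+6=10$ acts effectively on $\SO(8)$ and on $\Spin(8)$. The same holds for the compact forms.
\end{example}

We show that among simple groups this happens only in type $D_4$. Let us call a connected semisimple group {\it admissible} if it is simple or all its simple components are of types $A$ and $C$.

\begin{theorem}\label{main}
Let $G$ be an admissible algebraic group and $H\subset G$ be a closed subgroup with solvable identity component. If $G$ is not of type $D_4$, then
$$
\srk G/H\ \le\ 2\rk G-\rk H,
$$
with equality whenever $H$ lies in a torus. In particular, $\srk G=2\rk G$. In type $D_4$ one has $\srk G/H\le 10-\rk H$ and $\srk\SO(8)=\srk\Spin(8)=10$.
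\end{theorem}

For a closed manifold, the analogous invariant is known as the torus degree of symmetry. W.-Y.~Hsiang conjectured that it equals $2\rk K$ for a compact semisimple Lie group $K$; see~\cite{Wa}, and \cite{Hs} for the background. By Example~\ref{oct}, type $D_4$ has to be excluded.

\begin{theorem}\label{smooth}
Let $K$ be an admissible compact Lie group. Suppose that a compact torus $T$ acts smoothly and effectively on a closed manifold homotopy equivalent to $K$.
\begin{enumerate}
\item If $K$ is not of type $D_n$ with $n\ge4$, then $\dim T\le2\rk K$.
\item If $K$ is of type $D_n$ with $n\ge 4$, then $\dim T\le 3n-2$.
\item If $K$ is of type $D_n$ with $n\ge5$, and every subtorus with a fixed point acts equivariantly formally over $\QQ$, then $\dim T\le 2n$.
\end{enumerate}
\end{theorem}

Thus the conjecture holds for $\SU(n)$, $\Sp(n)$, $\SO(2n+1)$ and the five exceptional groups, and the torus degree of symmetry of $\SO(8)$ is ten. For smooth actions in type $D_n$, $n\ge5$, we do not settle the conjecture without the hypothesis in~(3). Algebraic actions satisfy this hypothesis automatically.

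In Section~\ref{two} we show that a torus of dimension greater than $2\rk K$ contains a circle whose fixed point set has a component with zero first Betti number. In Section~\ref{three} we exclude such circles outside the series $D_n$. The idea is that the exponents can only decrease on passing to the fixed point set, while the Frobenius maps for different primes force their product to remain divisible by the original product. Section~\ref{four} treats the series $D_n$ by means of $K$-theory. The theorems are deduced in Section~\ref{five}.

Hsiang's conjecture was verified for $\SU(3)$ and $G_2$ by Watabe~\cite{Wa}. We know of no earlier proof for an infinite series of simple groups. Rational homotopy theory gives the bound $(\dim K+\rk K)/2$, see~\cite{AH,GKR}. This is quadratic in the rank, and it is attained by the product of spheres with the rational homotopy type of $K$. Symmetries of homogeneous spaces with positive Euler characteristic were studied by rational methods in~\cite{Ha}. Our Lemma~\ref{rat} is a form of Allday's localization theorem for rational homotopy~\cite{Al,AP}, and Lemma~\ref{descent} uses the codimension one argument of Chang and Skjelbred~\cite{CS}. Lemma~\ref{nonsplit} is in the spirit of the Adams--Atiyah solution of the Hopf invariant one problem~\cite{AA}.

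\section{Loop spaces of fixed point sets}
\label{two}

In Sections~\ref{two}--\ref{four} all tori are compact. A {\it $T$-space} is a connected finite $T$-CW complex $Y$ with a fixed base point. For a closed subgroup $C\subseteq T$, we denote by $Y^C$ the component of the fixed point set containing the base point, and by $Y_C$ the Borel construction. We use the localization theorems in cohomology~\cite{AP} and in $K$-theory~\cite{Se} freely.

Fixed point sets need not be simply connected, so we work with the Eilenberg--Moore model of the loop space. The powers $Y^n$ form the usual cosimplicial model of $\Omega Y$. Let $L_C(Y;k)$ be the cohomology of the direct sum total complex of the cochain complexes $C^*((Y^n)_C;k)$. The index is omitted for the trivial group. We recall the standard properties of this construction for a field $k$, see~\cite{Re,Dw,AP}.

\begin{itemize}
\item $L_C(Y)$ is a nonnegatively graded commutative augmented $H^*(BC)$-algebra, natural in $Y$ and $C$. It equals $H^*(BC)\otimes L(Y)$ for the trivial action. It has Gysin and Bockstein sequences, inherited from the spaces $(Y^n)_C$.
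\item There is a convergent spectral sequence
$\mathrm{Tor}_{H_T^*(Y)}(H^*(BT),H^*(BT))\Rightarrow L_T(Y)$.
There is also a natural map $L_T(Y)\to H_T^*(\Omega Y)$, which is bijective for simply connected $Y$.
\item $L^0(Y;k)=k$ if and only if $H^1(Y;k)=0$. In this case $L_T(Y;k)$ is the equivariant cohomology of the loop space of the simply connected $k$-completion of $Y$. So it is a Hopf algebra of finite type whenever it is free over $H^*(BT)$.
\item $L(Y;\QQ)$ is a Hopf algebra. As an algebra, it is free on the generators of the minimal model of $Y$, shifted down by one. Its nonzero primitive elements are indecomposable.
\end{itemize}

We say that $L(Y)$ is {\it even} if it vanishes in odd degrees. For even algebras {\it we divide all degrees by two}. If $L(Y;\FF_p)$ is even, then the Bockstein sequence shows that the even part of $L(Y;\ZZ_{(p)})$ is torsion-free. Hence
\begin{equation}\label{lift}
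\text{an integral class that is nonzero in $L(Y;\FF_p)$ is nonzero in $L(Y;\QQ)$.}
\end{equation}

From now on $K$ is a compact simply connected semisimple group of rank $r$, and $X$ is a $T$-space homotopy equivalent to $K$. By Bott's theorem, $H^*(\Omega K;\ZZ)$ is even and torsion-free. Over $\QQ$ it is a polynomial algebra, and the degrees of the generators are the exponents of $K$.

Put $A=H^*(BT;\QQ)$ and regard characters of $T$ as linear forms in $A$. Let $Q(Y)$ and $Q_T(Y)$ be the modules of indecomposables of the augmented algebras $L(Y;\QQ)$ and $L_T(Y;\QQ)$.

\begin{lemma}\label{rat}
Let $S\subseteq T$ be a subtorus.
\begin{enumerate}
\item $L(X^S;\QQ)$ is an even polynomial algebra on $r$ generators. The $A$-module $Q_T(X^S)$ is free, and $Q_T(X^S)/A_+Q_T(X^S)=Q(X^S)$.
\item The restrictions $Q_T(X)\to Q_T(X^S)\to A\otimes Q(X^T)$ are injective. The determinant $\delta$ of their composition is, up to a constant, a product of characters. The determinant of the second map is the product of those factors of $\delta$ that vanish on $S$.
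\end{enumerate}
\end{lemma}

\begin{proof}
By the localization theorem and the spectral sequence, $L_T(X)\to L_T(X^S)$ becomes bijective after inverting the characters that are nontrivial on $S$. Here the other components of the fixed point set do not contribute to $\mathrm{Tor}$.

For $S=T$ we conclude that $Q(X^T)$ is even of dimension $r$. The same applies to any subtorus in place of $T$. Since $L(X^S)$ is even, the algebra $L_T(X^S)$ is free over $A$ with reduction $L(X^S)$. So it is a polynomial algebra over $A$, and (1) follows.

Injectivity in (2) is now clear. The determinant of the first map is a product of characters that are nontrivial on $S$. The second map is obtained by extension of scalars from the action of $T/S$. So its determinant is a product of characters of $T/S$.
\end{proof}

We call the factors of $\delta$ the {\it weights}, and the degrees of $Q(X^S)$ the {\it exponents} of $X^S$. The exponents are nonnegative integers. Injectivity of the restriction gives, for every $x$,
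\begin{equation}\label{dom}
\#\{\text{exponents of $X^S$ that are}\le x\}\ \ge\ \#\{\text{exponents of $K$ that are}\le x\}.
\end{equation}

\begin{definition}
The action of $T$ on $X$ is {\it faithful} if $H^{\dim K}(X^S;\QQ)=0$ for every nontrivial subtorus $S$. A subtorus $S$ is {\it small} if $H^1(X^S;\QQ)=0$.
\end{definition}

If $X^S$ has the same exponents as $K$, then $Q(X)\to Q(X^S)$ is bijective, and $X^S\to X$ induces an isomorphism in rational cohomology. For a faithful action this is impossible unless $S$ is trivial. In particular, the weights of a faithful action span the space of linear forms.

Let $e(S)$ be the number of zero exponents of $X^S$. Then $S$ is small if and only if $e(S)=0$. By Lemma~\ref{rat}, we have $e(S')\le e(S)$ for $S'\subseteq S$.

\begin{lemma}\label{descent}
Every subtorus $S$ contains a small subtorus of codimension at most $e(S)\le r$.
\end{lemma}

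\begin{proof}
We may assume that $S=T$ and $e(T)>0$. Take a nonzero $u\in Q(X^T)$ of degree zero. It does not lie in $Q_T(X)$, which is generated in positive degrees. Since $Q_T(X)$ is free, there is a weight $\alpha$ such that $u$ is not in the localization of $Q_T(X)$ at the prime ideal $(\alpha)$.

Put $S'=(\ker\alpha)^0$. By Lemma~\ref{rat}, this localization contains $Q_T(X^{S'})$. So the degree zero part of $Q(X^{S'})$ is a proper subspace of that of $Q(X^T)$. Thus $e(S')<e(T)$, and we proceed by induction.
\end{proof}

We turn to coefficients in $\FF_p$. For a circle $S$, write $H^*(BS)=\FF_p[t]$.

\begin{lemma}\label{step}
Let $Y$ be an $S$-space such that $L(Y;\FF_p)$ is even. Let $C\subset S$ be the subgroup of order $p$, and $Y'=Y^C$. Then $L(Y')$ is even, $L_S(Y)$ is free over $\FF_p[t]$ with $L_S(Y)/t=L(Y)$, and there is a natural isomorphism $L_S(Y')\cong L(Y')[t]$. The restriction
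$$
j\colon L_S(Y)\to L(Y')[t]
$$
is injective and becomes bijective after inverting $t$.
\end{lemma}

\begin{proof}
The Gysin sequence relating $L_S(Y)$ and $L(Y)$ shows that multiplication by $t$ is surjective on the odd part of $L_S(Y)$. So this part vanishes, $t$ is not a zero divisor, and $L_S(Y)/t=L(Y)$. By the localization theorem and the spectral sequence, $L_S(Y)[t^{-1}]\cong L_S(Y')[t^{-1}]$.

The circle bundle $BC\to BS$ has Euler class $pt=0$. Hence $L_S(Y')$ embeds into $L_C(Y')=H^*(BC)\otimes L(Y')$ and has no $t$-torsion. It follows that $L_S(Y')$ and $L(Y')=L_S(Y')/t$ are even.

Finally, apply the first paragraph to the action of $S/C$ on $Y'$. The generator of $H^*(B(S/C))$ maps to $pt=0$. So $L_{S/C}(Y')\to L_S(Y')$ factors through $L(Y')$ and induces the required isomorphism.
\end{proof}

Given a circle $S\subseteq T$ and a prime $p$, let $C_i\subset S$ be the subgroup of order $p^i$ and put $Y_i=X^{C_i}$. We obtain a finite chain
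\begin{equation}\label{chain}
X=Y_0\supseteq Y_1\supseteq\ldots\supseteq Y_l=F:=X^S.
\end{equation}
Lemma~\ref{step} applies successively to the action of $S/C_i$ on $Y_i$. In particular, all $L(Y_i;\FF_p)$ are even.

\begin{lemma}\label{h1}
If the circle $S$ is small, then $H_1(F;\ZZ)=0$ and $H^1(Y_i;\FF_p)=0$ for all $i$.
\end{lemma}

\begin{proof}
A based loop $\gamma$ in $F$ is an $S$-fixed point of $\Omega X$. It defines a section $s_\gamma\colon BS\to(\Omega X)_S$. Let $s_0$ be the section given by the constant loop. In rational cohomology $s_\gamma^*$ factors through $L(F;\QQ)[t]$. Since $L^0(F;\QQ)=\QQ$, we get $s_\gamma^*=s_0^*$.

By the Chern character, the same equality holds in complex $K$-theory. The space $(\Omega X)_S$ has a cell structure with even cells only. So every class in $K^0((\Omega X)_S;\ZZ/N)$ is integral, and $s_\gamma^*=s_0^*$ with coefficients in $\ZZ/N$ as well. Applying this to loop suspensions, we see that every class $u\in K^1(X_S,BS;\ZZ/N)$ pulls back to zero under $\gamma\colon S^1\times BS\to X_S$.

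Take $v\in\widetilde K^1(F;\ZZ/N)$. By localization, $\varepsilon v$ extends to such a class $u$, where $\varepsilon$ is a product of classes $1-\chi$ with nontrivial characters $\chi$. This $\varepsilon$ is not a zero divisor in $K^0(BS;\ZZ/N)$. Hence $\gamma^*v=0$ for all $v$ and $N$, and $\gamma$ is zero in $K_1(F)$.

The group $H_1(F;\ZZ)$ is finite. If $\gamma$ were nonzero in it, a map $F\to B\ZZ/n$ would detect this. But $H_1(B\ZZ/n;\ZZ)$ embeds into $K_1(B\ZZ/n)$, since the reduced Atiyah--Hirzebruch spectral sequence is concentrated in odd degrees. So $H_1(F;\ZZ)=0$.

By Lemma~\ref{step}, $L^0(Y_i;\FF_p)$ embeds into $L^0(F;\FF_p)=\FF_p$. This gives the second assertion.
\end{proof}

Thus for a small circle all $L(Y_i;\FF_p)$ are connected Hopf algebras of finite type, and the maps $j$ respect coproducts. Moreover, $L(F;\ZZ)$ is the loop space cohomology of the simply connected plus construction of $F$, and it is torsion-free. So the Poincar\'e series of $L(F;\FF_p)$ is $\prod(1-z^m)^{-1}$, where $m$ runs over the exponents of $F$.

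\section{Small circles}
\label{three}

Let $H$ be a connected even cocommutative Hopf algebra of finite type over $\FF_p$, and let $H(z)$ be its Poincar\'e series. We call $H$ {\it regular} if its graded left ideals satisfy the ascending chain condition and the module $\FF_p$ has finite projective dimension. Then $\FF_p$ has a finite resolution by finitely generated free modules, so $1/H(z)$ is a polynomial. A connected Hopf algebra is free over each Hopf subalgebra~\cite{MM}. Hence Hopf subalgebras of a regular $H$ are regular.

For a power $q$ of $p$ and a subspace $W$ of a commutative $\FF_p$-algebra, put $W^{[q]}=\{y^q: y\in W\}$.

\begin{lemma}\label{hopf}
Let $H$ be regular with $H(z)=\prod_i(1-z^{m_i})^{-1}$, and let $L$ be its graded dual. Then $L^{[q]}(z)$ is a rational function. The order of its pole at $z=1$ does not exceed the number of $m_i$ divisible by $q$.
\end{lemma}

\begin{proof}
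The map $y\mapsto y^q$ is an endomorphism of the Hopf algebra $L$. Let $I$ and $N$ be the image and the Hopf kernel of the dual endomorphism of $H$. Both are Hopf subalgebras, and
$$
L^{[q]}(z)=I(z^q),\qquad H(z)=N(z)\,I(z^q).
$$
So $1/I(z^q)$ is a polynomial dividing $\prod(1-z^{m_i})$. Its order of vanishing at $1$ equals its order of vanishing at a primitive $q$-th root of unity.
\end{proof}

We first consider the classical groups. If $K$ is a product of groups of types $A$ and $C$, let $B$ be the multiset of its exponents, and allow all primes $p$. If $K=\Spin(2n-1)$ or $K=\Spin(2n)$ with $n\ge4$, let $B=\{1,3,\ldots,2n-3\}$, and allow only odd primes. So $B$ consists of all exponents of $K$, except that $\Spin(2n)$ has one further exponent $n-1$.

For these primes $K$ has no $p$-torsion, and $H_*(\Omega K;\FF_p)$ is a polynomial algebra on $r$ generators. The tautological representation of a simple component gives a map $\Omega K\to\Omega\SU\simeq BU$. Pulling back the power sums, we get integral primitive classes $a_m$ of degrees $m\in B$. They are linearly independent modulo $p$, and
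$$
a_m\equiv(a_{m/q})^q \pmod p
$$
whenever a power $q$ of $p$ divides $m$. In a product, both classes here belong to the same component.

\begin{proposition}\label{classical}
Let $K$ be one of these groups and $S$ be a small circle. Then the product of the exponents of $X^S$ is a positive multiple of $\prod_{m\in B}m$.
\end{proposition}

\begin{proof}
Fix an allowed prime $p$ and consider the chain~\eqref{chain}. Let $H_i$ be the graded dual of $L(Y_i;\FF_p)$. We claim that all $H_i$ are regular. This is clear for $H_0$.

Compose $j$ with the substitution $t=1$. The images of the graded pieces of $L_{S/C_i}(Y_i)$ form an increasing exhaustive filtration of the coalgebra $L(Y_{i+1})$, with associated graded coalgebra $L(Y_i)$. The induced filtration of the cobar complex shows that $\mathrm{Ext}^s_{H_{i+1}}(\FF_p,\FF_p)$ vanishes whenever $\mathrm{Ext}^s_{H_i}(\FF_p,\FF_p)$ does. Further, the full dual $\prod_d(H_{i+1})_d$ of $L(Y_{i+1})$ is a complete filtered algebra with associated graded algebra $H_i$. So it is left Noetherian, and graded left ideals of $H_{i+1}$ satisfy the ascending chain condition. This proves the claim.

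Let $q$ be a power of $p$. Take homogeneous elements of $L(Y_i)$ whose $q$-th powers are linearly independent and have degrees at most $d$. Lift them to $L_{S/C_i}(Y_i)$. The $q$-th powers of the lifts are independent over $\FF_p[t]$. Applying $j$ and setting $t=1$, we obtain
$$
\dim L(Y_i)^{[q]}_{\le d}\ \le\ \dim L(Y_{i+1})^{[q]}_{\le d}.
$$
So the order of the pole of $L(X)^{[q]}(z)$ at $1$ does not exceed that of $L(F)^{[q]}(z)$.

Up to regrading, the dual of $L(X)^{[q]}$ is a Hopf subalgebra of the polynomial algebra $H_0$. By Borel's structure theorem, it is a polynomial algebra too. Its generators are dual to the primitive elements of $L(X)^{[q]}$, and these include all $a_m$ with $q\mid m$. By Lemma~\ref{hopf}, the number of exponents of $F$ divisible by $q$ is therefore at least the number of elements of $B$ divisible by $q$.

The exponents of $F$ are positive. It remains to sum over all powers $q$ of $p$, and to note that every prime dividing an element of $B$ is allowed.
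\end{proof}

For the exceptional groups we use the fact that every exponent other than $1$ is a prime power:
\begin{gather*}
G_2\colon 1,5;\qquad F_4\colon 1,5,7,11;\qquad E_6\colon 1,4,5,7,8,11;\\
E_7\colon 1,5,7,9,11,13,17;\qquad E_8\colon 1,7,11,13,17,19,23,29.
\end{gather*}

\begin{proposition}\label{exceptional}
Let $K$ be an exceptional simple group and $S$ be a small circle. Then $X^S$ has the same exponents as $K$.
\end{proposition}

\begin{proof}
Let $x$ generate $H^3(K;\ZZ)$, and let $q=p^s>1$ be an exponent of $K$. The known structure of $H^*(K;\FF_p)$, see~\cite[Chapter~VII]{MT}, shows that the class
$$
P^{p^{s-1}}\cdots P^pP^1x\in H^{2q+1}(K;\FF_p)
$$
is indecomposable and is the reduction of an integral class. Explicitly, for $q=p$ the group has no $p$-torsion and $P^1x$ is an exterior generator. The remaining classes are the generators $x_9=Sq^4Sq^2x$ and $x_{17}=Sq^8x_9$ for $E_6$ with $p=2$, and $x_{19}=P^3P^1x$ for $E_7$ with $p=3$. Their Bocksteins vanish, and these groups have no higher torsion.

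For an $H$-space, the loop suspension is injective on indecomposables of odd degree~\cite{Ka}. Let $\omega$ be the loop suspension of $x$. We conclude that $\omega^q$ is nonzero in $L(X;\FF_p)$ and is the reduction of an integral primitive class $y$.

Consider the chain~\eqref{chain}. Lift $\omega|_{Y_i}$ to an element $\widetilde\omega$ of the augmentation ideal of $L_{S/C_i}(Y_i)$. Since $L^0(Y_{i+1})=\FF_p$, we have $j(\widetilde\omega)=\omega|_{Y_{i+1}}$, with no term involving $t$. The map $j$ is injective, so $\omega^q|_{Y_i}\ne0$ implies $\omega^q|_{Y_{i+1}}\ne0$.

By~\eqref{lift}, the class $y|_F$ is a nonzero primitive element of $L(F;\QQ)$. So $q$ is an exponent of $F$. The same holds for the exponent $1$, because $\omega|_F\ne0$. Since the $r$ exponents of $K$ are distinct, the assertion follows.
\end{proof}

\begin{proposition}\label{bound}
Let $K$ be admissible and the action of $T$ on $X$ be faithful. Then $\dim T\le r$, unless $K=\Spin(2n)$ with $n\ge4$. In the latter case $\dim T\le 2n-2$.
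\end{proposition}

\begin{proof}
By Lemma~\ref{descent}, there is a small subtorus $S$ of dimension $k\ge\dim T-r$. Suppose that $K$ is not $\Spin(2n)$, $n\ge 4$. By~\eqref{dom} and Propositions~\ref{classical} and~\ref{exceptional}, the fixed point set of any circle in $S$ has the exponents of $K$. Faithfulness gives $k=0$.

Let $K=\Spin(2n)$. Choose $k$ independent weights of $S$. The successive intersections of their kernels give a flag of small subtori $S=S_k\supset\ldots\supset S_0=\{1\}$. By Lemma~\ref{rat}, the products of the exponents of $X^{S_k},\ldots,X^{S_0}$ strictly increase. For $i>0$, a general circle in $S_i$ has the same fixed points as $S_i$. So all these products are positive multiples of $\prod_{m\in B}m$. The last one equals $(n-1)\prod_{m\in B}m$. Hence $k\le n-2$.
\end{proof}

\section{Even orthogonal groups}
\label{four}

In this section $K=\Spin(2n)$ with $n\ge5$, and $B=\{1,3,\ldots,2n-3\}$. We assume that the action of $T$ on $X$ is faithful and {\it equivariantly formal}, that is, $H_T^*(X;\QQ)\to H^*(X;\QQ)$ is surjective.

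For any subtorus $S$, the ring $H_S^*(X;\QQ)$ is then an exterior algebra over $H^*(BS;\QQ)$. By localization, the fixed point set is connected and $H^*(X^S;\QQ)$ is an exterior algebra on $n$ generators. The loop suspension identifies the indecomposables of these algebras with $Q_S(X)$ and $Q(X^S)$. In particular, $L(X^S;\QQ)$ is generated by primitive elements.

\begin{proposition}\label{dn}
Under these assumptions $\dim T\le n$.
\end{proposition}

We show that a larger torus would split off a sphere from $K$ on the level of $K$-theory, and that this is impossible.

\begin{lemma}\label{const}
Let $S$ be a small circle and $p$ be a prime dividing $m\in B$. Then, in the chain~\eqref{chain}, each class $a_m|_{Y_i}$ is nonzero modulo $p$. It has a lift $\widetilde a\in L_{S/C_i}(Y_i;\FF_p)$ with $j(\widetilde a)=a_m|_{Y_{i+1}}$.
\end{lemma}

\begin{proof}
Let $M$ be the multiset of exponents of $F$. For an odd prime $p$, denote by $\PP(Y_i)$ the space of primitive elements of $L(Y_i;\FF_p)$. The primitive elements of $L_{S/C_i}(Y_i)$ form a saturated $\FF_p[t]$-submodule of rank $\dim\PP(Y_{i+1})$. So $\dim\PP(Y_{i+1})\le\dim\PP(Y_i)$. On the other hand, $\dim\PP(X)=n$, and integral primitive classes give $n$ independent elements of $\PP(F)$. Hence all these spaces have dimension $n$, every element of $\PP(Y_i)$ has a primitive lift, and the degrees of $\PP(F)$ form the multiset $M$.

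Lifting primitive elements as in the proof of Proposition~\ref{classical}, we get, for every $x$ and every power $q$ of $p$,
\begin{equation}\label{prim}
\#\{b\in B: q\mid b,\ b\le x\}\ \le\ \dim\PP(Y_0)^{[q]}_{\le x}\ \le\ \ldots\ \le\ \dim\PP(F)^{[q]}_{\le x}.
\end{equation}

Let us determine $M$. Put $M_0=B\sqcup\{n-1\}$, and let $D(x)\ge0$ be the difference of the two sides of~\eqref{dom}. Writing $\prod M$ for the product of the elements of $M$, we have
\begin{equation}\label{int}
\log\frac{\prod M_0}{\prod M}=\int_1^\infty D(x)\,\frac{dx}{x}.
\end{equation}
Let $a$ be the least $x<n-1$ with $D(x)>0$. If there is no such $x$, put $a=n-1$. Then $M$ and $B$ agree below $a$, and $a$ occurs in $M$ more often than in $B$.

Suppose that an odd prime power $q$ divides $a$. The part of $\PP(F)^{[q]}$ of degree $a$ comes from degree $a/q<a$. So its dimension is at most one, and it is zero if $a\notin B$. By~\eqref{prim}, the multiset $M$ therefore contains strictly more multiples of $q$ than $B$ does. For the other odd prime powers it contains at least as many. Since $a\in M$ and $\prod B$ is odd, we conclude that $a\prod B$ divides $\prod M$. Thus the integral~\eqref{int} is at most $\log((n-1)/a)$.

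Suppose that $D(x)=0$ for some $x<n-1$. By~\eqref{prim}, the product of the elements of $B$ up to $x$ divides the product of the elements of $M$ up to $x$. This forces $D=0$ on $[1,x]$. Hence $D\ge1$ on $[a,n-1)$. Comparing with the bound for the integral, we see that $D$ is the indicator function of this interval. In other words,
$$
M=B\sqcup\{a\}.
$$

Now take $q=p$. By the description of $M$ and the estimate in degree $a$, all inequalities in~\eqref{prim} are equalities. So every $\PP(Y_i)^{[p]}$ has dimension one in each degree $m\in B\cap p\ZZ$ and vanishes in the other degrees.

Assume by induction that the classes $a_m|_{Y_i}$, $m\in B\cap p\ZZ$, form a basis of $\PP(Y_i)^{[p]}$. Lift them to $p$-th powers of primitive elements. Under $j$ these lifts go to independent homogeneous elements of $\PP(Y_{i+1})^{[p]}[t]$. The corresponding matrix is triangular with respect to the degree, so its diagonal entries are nonzero. This means that $a_m|_{Y_{i+1}}\ne0$. Subtracting multiples of the lifts of lower degree, we remove all terms involving $t$.
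\end{proof}

\begin{lemma}\label{two-circles}
If $\dim T>n$, then there is a two-dimensional subtorus $S$ such that the kernel of the restriction $\rho\colon Q(X)\to Q(X^S)$ is a line in degree $n-1$.
\end{lemma}

\begin{proof}
We first find two distinct small circles. If $e(T)<n$, Lemma~\ref{descent} gives a small subtorus of dimension at least two. Let $e(T)=n$. Take a small circle $S_1$ and a weight $\alpha$ that does not vanish on it. For $T'=(\ker\alpha)^0$, the space $X^{T'}$ has a positive exponent by Lemma~\ref{rat}. So $e(T')\le n-1<\dim T'$, and $T'$ contains a small circle $S_2\ne S_1$.

Put $S=S_1S_2$ and $Z=X^{S_1}$. Take $m\in B$ with $m>1$ and a prime $p\mid m$. By Lemma~\ref{const} for $S_1$, the class $a_m|_Z$ is nonzero modulo $p$. Consider the chain~\eqref{chain} for $S_2$ and the subspaces $Z_i=Z^{C_i}\subseteq Y_i$. Since $L(Z;\FF_p)$ is even, Lemma~\ref{step} applies to all $Z_i$.

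Restrict the lift from Lemma~\ref{const} to $Z_i$. We get a lift of $a_m|_{Z_i}$ whose image under the injective map $j$ is $a_m|_{Z_{i+1}}$. By induction, $a_m|_{X^S}$ is nonzero modulo $p$. By~\eqref{lift}, it is nonzero over $\QQ$. For $m=1$ the same argument works over $\QQ$ in one step, because $L^0(X^{S_1};\QQ)=L^0(X^{S_2};\QQ)=\QQ$.

So $\rho(a_m)\ne0$ for all $m\in B$. Hence $\ker\rho$ lies in degree $n-1$ and has dimension at most one. It is nonzero by faithfulness.
\end{proof}

For a connected finite complex $Y$, let $P(Y)$ be the module of indecomposables of the augmented $\ZZ/2$-graded ring $K^*(Y)\otimes\ZZ_{(2)}$. By Hodgkin's theorem~\cite{Ho}, $K^*(K)$ is the exterior algebra on the indecomposables of the representation ring $R(K)$. So the Chern character embeds $P(X)$ as a lattice in the graded space $Q(X)$.

\begin{lemma}\label{split}
Let $S$ be as in Lemma~\ref{two-circles}. Then $P(X)=P'\oplus\ZZ_{(2)}w$, where $w$ is homogeneous of degree $n-1$ and $P'\otimes\QQ$ is a graded subspace.
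\end{lemma}

\begin{proof}
We may assume that $T=S$. Put $F=X^S$ and $U=\rho(Q(X))$, and choose a homogeneous $u\in Q(F)\setminus U$. We first show that
\begin{equation}\label{U}
1\otimes U\ \subseteq\ Q_S(X)\quad\text{inside}\quad A\otimes Q(F).
\end{equation}
The quotient $(A\otimes Q(F))/Q_S(X)$ is generated by $u$, so it is isomorphic to $A/(\delta)$. Write $\delta=\prod\alpha^{k_\alpha}$ with pairwise non-proportional $\alpha$. By faithfulness there are at least two factors.

A homogeneous $b\in U$ maps to $fu$ in this quotient, where $f\in A$ has degree $d=\deg b-\deg u$. Since $b\in U$, the polynomial $f$ has no constant term. So we may assume that $d>0$. For $S'=(\ker\alpha)^0$, the quotient by $Q_S(X^{S'})$ is $A/(\alpha^{k_\alpha})$, and it is defined over $\QQ[\alpha]$. Hence
$$
f\equiv c_\alpha\alpha^d\pmod{\alpha^{k_\alpha}}\qquad\text{with } c_\alpha\in\QQ.
$$
In particular, every $\alpha$ divides $f$. If $d<k_\alpha$ for some $\alpha$, then $f=c_\alpha\alpha^d$, and divisibility by another weight gives $f=0$. Otherwise $\delta$ divides $f$. This proves~\eqref{U}.

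We pass to $K$-theory. Let $I$ be the augmentation ideal of $R(S)$, and let $R$ be the localization of $R(S)$ at the maximal ideal $(2)+I$. This is a factorial ring. The spectral sequence $H^*(BS;K^*(X))\Rightarrow K^*(X_S)$ is torsion-free and degenerates over $\QQ$, so it degenerates. By the completion theorem~\cite{AS}, $K_S^*(X)\otimes_{R(S)}R$ is an exterior algebra over $R$. Its module of indecomposables $P_S$ is free, and $P_S/IP_S=P(X)$.

The restriction $P_S\to R\otimes P(F)$ becomes bijective after inverting a product $\varepsilon$ of classes $1-\chi$ with $\chi\ne1$. So it is injective. Since $\varepsilon$ is prime to $2$, the module $P(F)$ is free, and thus it is a lattice in $Q(F)$.

Put $U_0=P(F)\cap U$. We claim that $U_0\subseteq P_S$. For $b\in U_0$, the ideal $\{g\in R: gb\in P_S\}$ is generated by a divisor $h$ of $\varepsilon$. Let $b$ be homogeneous. The Chern character identifies the completions of $P_S\otimes\QQ$ and $Q_S(X)$ at the augmentation ideals. So~\eqref{U} gives $h(1)\ne0$.

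If $h$ is not a unit, it vanishes at some $\zeta\in S$ whose order $N$ is a power of two. Apply the Adams operation $\psi^N$ to $hb\in P_S$. It multiplies $b$ by a power of $N$, so $h$ divides $2^k\psi^N(h)$ for some $k$. But $\psi^N(h)(\zeta)=h(1)\ne0$, a contradiction. So $b\in P_S$.

For an arbitrary $b\in U_0$, some $2^kb$ is a sum of homogeneous elements of $U_0$. Then $h$ divides both $2^k$ and $\varepsilon$, and again it is a unit. The claim is proved.

The composition $U_0\to P_S\to P(X)$ is compatible with the gradings. It is a section of the restriction $P(X)\to U_0$, whose kernel has rank one and degree $n-1$.
\end{proof}

The next lemma completes the proof of Proposition~\ref{dn}.

\begin{lemma}\label{nonsplit}
For $n\ge5$, the lattice $P=P(\Spin(2n))$ has no decomposition as in Lemma~\ref{split}.
\end{lemma}

\begin{proof}
The space $P\otimes\QQ$ consists of Weyl group invariants in $x_1,\ldots,x_n$ modulo constants and decomposables. Let the pair $(f,\alpha)$ denote the class of $\sum_i g(x_i)+\alpha x_1\cdots x_n$, where $g$ is an even power series and $f=g'/2$ is taken modulo $x^{2n-1}$. Then $(x^m,0)$ has degree $m$, and $(0,1)$ has degree $n-1$.

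The ring $R(K)$ is generated by the first $n-2$ exterior powers of the vector representation and by the two half-spin representations. By Newton's formulas and the characters of the latter, $P$ has the basis
$$
v_k=(\sinh kx,\,0),\quad 1\le k\le n-2,\qquad
\Delta_\pm=\bigl(2^{n-3}\tanh(x/2),\,\pm\tfrac12\bigr).
$$
A decomposition gives a vector $w\in P$ and a functional $\varphi\colon P\to\ZZ_{(2)}$ with $\varphi(w)=1$, of the form
$$
w=\Bigl(\beta\,\frac{x^{n-1}}{(n-1)!},\ \alpha\Bigr),\qquad
\varphi(f,\alpha')=\lambda\alpha'+\mu f^{(n-1)}(0).
$$
For odd $n$ we have $\beta=0$ and may take $\mu=0$. All congruences below are in $\ZZ_{(2)}$.

Evaluation on $v_1$ gives $\mu\in\ZZ_{(2)}$. The fourth derivative of $\tanh$ is eight times an integer polynomial in $\tanh$, and so are all higher derivatives. Since
$$
\varphi(\Delta_+)=\frac\lambda2+\frac\mu4\tanh^{(n-1)}(0),
$$
the number $\lambda$ is even. Write $w=\sum c_kv_k+c_+\Delta_++c_-\Delta_-$ and $c=c_++c_-$. It suffices to show that $c$ and $\beta$ are even. Indeed, then $\alpha=(c_+-c_-)/2$ lies in $\ZZ_{(2)}$, and $\varphi(w)=\lambda\alpha+\mu\beta$ is even.

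If $n$ is odd, then $\beta=0$. The first components of $v_1,\ldots,v_{n-2},\Delta_+$ are linearly independent, so $c=0$.

Let $n\ge6$ be even. Divide the first component of $w$ by $\sinh x$ and put $y=\sinh(x/2)$. We have $\sinh kx/\sinh x\in\ZZ[4y^2]$, and $\tanh(x/2)/\sinh x=1/(2(1+y^2))$. Further,
$$
\frac{x^{n-1}}{\sinh x}=\frac{2^{n-2}}{ny}\,\frac{d}{dy}(\operatorname{arcsinh}y)^n
=(2y)^{n-2}(b_0+b_1y^2+b_2y^4+\ldots),
$$
where
$$
b_0=1,\qquad b_1=-\frac{n+2}{6},\qquad b_2=\frac{(n+4)(5n+22)}{360}.
$$
The resulting identity holds modulo $y^{2n-2}$. Since $n+2<2n-2$, we may compare the coefficients of $y^{n-2}$, $y^n$ and $y^{n+2}$. With $\gamma=(-1)^{n/2-1}\,4\beta/(n-1)!$ we obtain
$$
\gamma b_i\equiv(-1)^ic\pmod 4,\qquad i=0,1,2.
$$
So $\gamma\in\ZZ_{(2)}$. As $8$ divides $(n-1)!$, the number $\beta$ is even. If $c$ were odd, we would have $b_1\equiv-1$ and $b_2\equiv1\pmod 4$. The first congruence gives $n\equiv4\pmod 8$. But then $b_2$ is even, a contradiction.
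\end{proof}

\section{Tori acting on homogeneous spaces}
\label{five}

Let a compact torus $T$ act on a finite $T$-CW complex homotopy equivalent to the simply connected group $K$, possibly without fixed points. If $d$ is the largest dimension of a stabilizer, then a general subtorus of dimension $\dim T-d$ acts with finite stabilizers. By the Allday--Halperin theorem~\cite{AH}, a torus acting with finite stabilizers on such a complex has dimension at most $r=\rk K$. Hence
\begin{equation}\label{fixed}
\text{some subtorus of dimension at least $\dim T-r$ has a fixed point.}
\end{equation}
We also use that a compact smooth $T$-manifold is a finite $T$-CW complex~\cite{Il}.

\begin{proof}[Proof of Theorem~\ref{smooth}]
Passing to finite coverings of the manifold and of the torus, we may assume that $K$ is simply connected and the action has finite kernel. This does not change rational cohomology. Fixed point sets of nontrivial subtori are submanifolds of smaller dimension. So the subtorus in~\eqref{fixed} acts faithfully, and Propositions~\ref{bound} and~\ref{dn} give the three assertions.
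\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By the Lefschetz principle we may take $\kk=\mathbb{C}$. We may also assume that $G$ is simply connected. Let an algebraic torus $T_0$ act on $G/H$ effectively. A finite covering of $T_0$ acts on $G/H^0$.

Let $U$ be the unipotent radical of $H^0$. Then $G/U\to G/H^0$ is a principal bundle under a torus of dimension $\rk H$. Every line bundle on a normal variety can be linearized with respect to a torus action~\cite{KKLV}. So an algebraic torus $\mathbb{T}$ of dimension $\dim T_0+\rk H$ acts on $X=G/U$ with finite kernel. Let $T\subset\mathbb{T}$ and $K\subset G$ be maximal compact subgroups. Then $X$ is homotopy equivalent to $K$.

The variety $X$ is quasiaffine, so it embeds into a $\mathbb{T}$-module as a locally closed subset. Let $f_1,\ldots,f_s$ be semiinvariants whose common zeros in the closure of $X$ form the complement of $X$. The function $\|x\|^2+(\sum|f_i(x)|^2)^{-1}$ is proper, $T$-invariant and semialgebraic. So it has finitely many critical values, and $X$ retracts equivariantly onto a compact $T$-manifold with boundary. Hence the results above apply to $X$.

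We check faithfulness. The fixed point set $Z$ of a nontrivial subtorus is a proper smooth closed subvariety of $X$. Its preimage in $G$ is homotopy equivalent to $Z$ and is affine of dimension less than $\dim G$. So it has no cohomology in degree $\dim_{\mathbb C}G=\dim K$.

We check equivariant formality for a subtorus $S$ with a fixed point. The spectral sequence $H^*(BS;\QQ)\otimes H^*(X;\QQ)\Rightarrow H_S^*(X;\QQ)$ is compatible with mixed Hodge structures~\cite{Ar}. The ring $H^*(BS;\QQ)$ is pure. A primitive generator $x$ of $H^*(X;\QQ)=H^*(G;\QQ)$ of degree $2m+1$ has Hodge weight $2m+2$, see~\cite[Section~9.1]{De}. A monomial of total degree $2m+2$ with $k$ exterior factors has Hodge weight $2m+2+k$. So the first nonzero differential would send some generator $x$ into $H^*(BS;\QQ)$. This is impossible because there is a fixed point.

Now~\eqref{fixed} and Propositions~\ref{bound} and~\ref{dn} give $\dim T_0+\rk H\le 2\rk G$ outside type $D_4$, and $\dim T_0+\rk H\le10$ in type $D_4$. The lower bounds were given in the Introduction.
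\end{proof}

\begin{remark}
The assumption on $H$ cannot be dropped. The symplectic group of rank $n$ acts transitively on the toric variety $\kk^{2n}\setminus\{0\}$, with a stabilizer of rank $n-1$. Here the extra torus comes from a larger transitive group, as it does for all varieties in~\cite{AG}. We do not know whether the symmetry rank of an arbitrary homogeneous space $G/H$ is bounded by a linear function of $\rk G$.
\end{remark}

\begin{remark}
A smooth circle action with a fixed point on a product of odd-dimensional spheres need not be equivariantly formal, by an example of Bredon~\cite[Chapter~VII]{Br}. For this reason Sections~\ref{two} and~\ref{three} make no formality assumption. By Theorem~\ref{smooth}, a counterexample to Hsiang's conjecture for a simple group not of type $D_4$ would have to be of type $D_n$, $n\ge5$, and would involve an action of this kind.
\end{remark}

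\end{document}
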